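\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Pseudo-Anosov flows, pairs of pants, and unavoidable perfect fits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic 3-manifolds with arbitrarily large first Betti number on which every pseudo-Anosov flow has perfect fits. Thus the Gabai--Mosher existence theorem has no analogue for flows without perfect fits. The examples are Dehn fillings of manifolds glued from blocks along thrice-punctured spheres. As an application, we obtain left-orderable closed hyperbolic 3-manifold groups with no uniform quasimorphism, no minimal zipper and no CaTherine wheel.
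\end{abstract}

\maketitle

\section{Introduction}

Pseudo-Anosov flows without perfect fits were singled out by Fenley \cite{Fen99, Fen12} as a class of flows that share many features of pseudo-Anosov suspensions. They are the pseudo-Anosov flows in which no closed orbit is freely homotopic to the reverse of a closed orbit, multiples allowed \cite{Fen16}. On a closed hyperbolic 3-manifold such a flow is quasigeodesic \cite{Fen12}, and by a construction of Agol and Gu\'eritaud it is encoded by a veering triangulation of the complement of its singular orbits, see \cite{LMT23}. Recent work includes finiteness and rigidity theorems for these flows \cite{BTZ26, LT26} and a description of them in terms of the fundamental group \cite{CL26}.

Which closed hyperbolic 3-manifolds carry such a flow? Fibered ones do. More generally, a closed oriented hyperbolic 3-manifold with $b_1>0$ has finite depth taut foliations \cite{Gab83}, and the construction of Gabai and Mosher \cite{Mos96} produces pseudo-Anosov flows from these. The construction involves many choices, and one may hope that some choice, or some other construction, always avoids perfect fits. We show that this is not so.

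\begin{thm} \label{thm:main}
For every $N\geq 1$ there is an oriented one-cusped hyperbolic 3-manifold $X$, with a basis $\lambda,\tau$ of its peripheral subgroup, that has the following property. Fix $m\geq 19$. For all sufficiently large $q$ coprime to $m$, the Dehn filling $M=X(q\lambda-m\tau)$ is a closed hyperbolic 3-manifold with $b_1(M)\geq N$ that carries no pseudo-Anosov flow without perfect fits.
\end{thm}

The theorem covers all flows. Nothing is assumed about their singular orbits, the orientability of their foliations, or transversality to a surface.

Calegari and Loukidou \cite{CL26} prove that for a closed hyperbolic 3-manifold with fundamental group $G$, there are bijections between orbit equivalence classes of pseudo-Anosov flows without perfect fits, conjugacy classes of $G$-CaTherine wheels, minimal $G$-zippers, and components of the space of uniform quasimorphisms on $G$. Since $b_1>0$ implies that $G$ is left-orderable \cite{BRW05}, we get the following.

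\begin{cor}
The fundamental groups of the manifolds $M$ in Theorem \ref{thm:main} are left-orderable, but they have no uniform quasimorphism, no minimal zipper and no CaTherine wheel.
\end{cor}

We compare Theorem \ref{thm:main} with earlier nonexistence results. Calegari and Dunfield \cite{CD03} and Fenley \cite{Fen07} found closed hyperbolic manifolds with no pseudo-Anosov flow at all, and Roberts, Shareshian and Stein \cite{RSS03} found ones with no Reebless foliation. These are rational homology spheres. To our knowledge, flows without perfect fits had not been excluded on any closed hyperbolic manifold with $b_1>0$.

Schmalian, Schleimer--Segerman and Hall found cusped hyperbolic manifolds with no veering triangulation, see \cite{Hal26} and the references there. Such results exclude only flows whose singular orbits all lie at the cusps. For example, they apply to the Whitehead link complement, which is fibered. For our cusped manifolds, further singular orbits do not help.

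\begin{cor} \label{cor:cusped}
Let $X$ be as in Theorem \ref{thm:main} and let $L\subset X$ be a possibly empty link. Then $X\setminus L$ has no veering triangulation whose ladderpole class meets every meridian of $L$ at least three times.
\end{cor}

Here veering triangulations are transverse, and the ladderpole class is normalized so that its intersection number with a slope is the number of prongs after filling along that slope.

We briefly explain the proof. The manifold $X$ contains pairs of pants whose three oriented boundary curves all represent $\lambda$. If $g$ is the class of the filling core, this gives relations $abc=1$ among conjugates of $g^m$. Given a flow without perfect fits, we use these relations to show that the core is a singular orbit and that the pants are homotopic to transverse surfaces. Now $X$ contains the double of a block $\Theta$, obtained by cutting a pretzel link complement along a Seifert surface. We show that the flow can cross $\Theta$ in only one direction. This is incompatible with the doubling.

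Using leaf spaces to obstruct flows and laminations goes back to \cite{RSS03, Fen07}. We also use the projection of a transverse surface to the orbit space, as in \cite{CLR94}, partial sections in the style of Fried \cite{Fri83}, and a periodicity argument modeled on that of Fine and Wilf \cite{FW65}.

The paper is organized as follows. Section \ref{sec:background} collects background, and Section \ref{sec:construction} constructs $X$. In Section \ref{sec:free} we show that $g$ has a fixed point in the orbit space. In Section \ref{sec:pants} we build the transverse pants. In Section \ref{sec:block} we analyze $\Theta$ and finish the proofs. Section \ref{sec:questions} lists some questions.

{\bf Notational conventions.} Throughout this paper,
\begin{itemize}
\item 3-manifolds are oriented, and Anosov flows count as pseudo-Anosov flows;
\item $[Y,Z]$ is the segment between two points of a tree, and a \textit{direction} at $Y$ is a component of the complement of $Y$;
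\item $A,B,C$ denote the fixed points of group elements $a,b,c$.
\end{itemize}

\section{Background} \label{sec:background}

\subsection{Pseudo-Anosov flows without perfect fits}

Let $\phi$ be a pseudo-Anosov flow on a closed hyperbolic 3-manifold $M$, and let $G=\pi_1M$. The flow is transitive \cite{Mos92}, so its closed orbits are dense and so is each stable leaf. We have $\widetilde M\cong\OO\times\mathbb R$, where the \textit{orbit space} $\OO$ is a plane \cite{FM01}. The group $G$ acts on $\OO$, preserving the orientation and the singular stable and unstable foliations.

The two leaves through a point consist of rays, called its \textit{prongs}. Together they cut $\OO$ into open \textit{quadrants}. A stable leaf and an unstable leaf meet at most once. By an index count, a disc with four convex corners bounded by two stable and two unstable arcs is a \textit{rectangle}, that is, it is foliated as a product. A \textit{perfect fit} is a properly embedded rectangle with one corner removed.

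Suppose that $\phi$ has no perfect fits. We use the following standard facts. See \cite{Fen99, Fen16} for (F1) and (F2), \cite[Section 4]{LMT23} for (F3), and \cite{Fen12} for (F4) and (F5). A general reference is \cite{BM25}.

\begin{enumerate}[label=(F\arabic*)]
\item A nontrivial element of $G$ fixes at most one point of $\OO$. If it preserves a leaf, it fixes a point of that leaf. Such points are called \textit{periodic}. Their stabilizers are cyclic, singular points are periodic, and a leaf has at most one periodic point. If $a\neq1$ fixes $A$ and all its prongs, then one of $a^{\pm1}$ moves the points of the unstable prongs away from $A$ and those of the stable prongs towards $A$. We call that element \textit{positive}.
\item The stable and unstable leaf spaces $T^s$ and $T^u$ are Hausdorff, so they are trees. An unstable arc embeds in $T^s$, and a stable arc embeds in $T^u$.
\item Each quadrant of a periodic point $A$ contains a singular point that is opposite to $A$ in some rectangle.
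\item $\OO$ has an ideal circle $\partial\OO$, on which $G$ acts. Distinct ends of leaves have distinct ideal points. A \textit{chord} is the pair of ideal points of a nonsingular leaf, or of two adjacent prongs of a singular leaf. The chords of one foliation are pairwise unlinked, and form a closed subset of the space of pairs of distinct points. Every ideal point has arbitrarily small neighborhoods bounded by chords.
\item If $x$ fixes no point of $\OO$, then it has exactly two fixed points on $\partial\OO$, a source $x^-$ and a sink $x^+$. They are not ideal points of leaves. The leaves separating them form a line in $T^s$ and a line in $T^u$, along which $x$ translates. Two such elements with a common ideal fixed point commute.
\end{enumerate}

For (F3), one widens a small rectangle at $A$ until its side meets a singular point. The last statement in (F5) comes from the equivariant map $\partial\OO\to\partial\mathbb H^3$.

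\subsection{Axes in trees}

An \textit{axis} of a homeomorphism of a tree is an invariant open arc containing no fixed point. We orient it in the direction of motion. Two axes \textit{overlap coherently} if they share a nondegenerate segment on which their orientations agree. The next lemma is familiar for isometries \cite{CM87}. Our actions are not isometric, so we include a proof.

\begin{lemma} \label{lem:tree}
Let $a,b,c$ be homeomorphisms of a tree $T$ with $abc=1$ and with axes $\rho_a,\rho_b,\rho_c$. Assume:
\begin{enumerate}[label=(T\arabic*)]
\item two of these axes that do not overlap coherently either meet in a compact segment, or are joined by an arc that meets them only at its endpoints;
\item none of the three elements has a second axis meeting the chosen axes of the other two.
\end{enumerate}
Then after a cyclic permutation of $a,b,c$, one of the following holds.
\begin{enumerate}[label=(\roman*)]
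\item $\rho_a$ and $\rho_b$ overlap coherently, and $\rho_a\cap\rho_b\subset\rho_c$. If $\rho_a\cap\rho_b$ is the oriented segment $[\alpha,\alpha']$, then $\rho_a\cap\rho_c=[\alpha,a\alpha']$.
\item $\rho_a\cap\rho_b$ has at most one point. The segment $\rho_a\cap\rho_c$ is a fundamental domain for $a$, and $\rho_c$ runs first along $\rho_a$ and later along $\rho_b$.
\item Any two of the axes share a nondegenerate segment. On each axis, the two shared segments are adjacent and together form a fundamental domain.
\end{enumerate}
In cases (ii) and (iii), the pair of pants with boundary classes $a,b,c$ has a spine $\Gamma$, with vertices of valence $3$ or $4$, whose universal cover $\widetilde\Gamma$ embeds equivariantly in $T$. The boundary lines of $\widetilde\Gamma$ are the translates of the three axes, and the nondegenerate segments shared by two of $\rho_a,\rho_b,\rho_c$ are edges.
\end{lemma}

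\begin{proof}
Suppose $\rho_a$ and $\rho_b$ overlap coherently. For $p\in\rho_a\cap\rho_b$, the translates of $[b^{-1}p,p]\cup[p,ap]$ under powers of $ab$ fit together without backtracking. By (T2) their union is $\rho_c$. Taking $p=\alpha$ and $p=\alpha'$ shows that $\rho_c$ leaves $\rho_a$ at $\alpha$ and at $a\alpha'$. This is (i).

Suppose $\rho_a\cap\rho_b$ has at most one point, and let $[\beta,\alpha]$ be the possibly degenerate arc from $\rho_b$ to $\rho_a$. In the same way, the translates of
$$[b^{-1}\beta,\beta]\cup[\beta,\alpha]\cup[\alpha,a\alpha]\cup[a\alpha,a\beta]$$
form $\rho_c$, traversed in the direction of $ab=c^{-1}$. This is (ii). Here $\Gamma$ consists of two loops $a,b$ joined by a possibly degenerate edge.

In the remaining case, any two axes share a nondegenerate compact segment, with opposite orientations. Three pairwise intersecting subtrees have a common point. Here there is only one, since three orientations cannot be pairwise opposite. So $I=\rho_a\cap\rho_b$ and $J=\rho_a\cap\rho_c$ meet in exactly one point. The same argument applies with $\rho_c$ replaced by $a^{-1}\rho_c=b\rho_c$, so $I$ and $a^{-1}J$ also meet in exactly one point. Hence $a^{-1}J,I,J$ are consecutive on $\rho_a$. By symmetry we get (iii), and $\Gamma$ is a theta graph.

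In both cases the map $\widetilde\Gamma\to T$ is locally injective. Indeed, two edges at a vertex lie on a common boundary line, unless they are opposite edges at a vertex of valence $4$. In that case they lie on two axes that share only that vertex. A locally injective map between trees is injective.
\end{proof}

\subsection{Pants triples and Dehn filling}

Let $X$ be a one-cusped hyperbolic 3-manifold. A \textit{pants triple} is a triple of pairwise noncommuting parabolic elements $a,b,c\in\pi_1X$ with $abc=1$. Write $|a|$ for the translation length of $a$ on the boundary of the maximal cusp. Recall that $|a|\geq1$, so the cusp torus has area at least $\sqrt3/2$. Normalize $a$ and $b$ to be upper and lower unipotent matrices. Then $\operatorname{tr}(ab)=-2$, which gives
\begin{equation} \label{eq:pants}
|a|\,|b|\,e^{d}=4,
\end{equation}
where $d\geq0$ is the distance between the horoballs at $A$ and $B$. In particular, there are only finitely many conjugacy classes of pants triples.

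\begin{lemma} \label{lem:filling}
Fix finitely many nontrivial elements of $\pi_1X$. All but finitely many Dehn fillings $M$ of $X$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $M$ is hyperbolic and the core is a simple closed geodesic.
\item The given elements are nontrivial in $\pi_1M$.
\item Pants triples with conjugate images in $\pi_1M$ are conjugate in $\pi_1X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Thurston's Dehn filling theorem \cite{Thu79}, (i) holds, and along any sequence of distinct slopes the holonomy groups converge to $\pi_1X$ algebraically and geometrically. This gives (ii). If (iii) fails infinitely often, it does so for one fixed pair of triples. Both triples generate nonelementary groups, so the conjugating elements stay bounded in $\mathrm{PSL}_2\mathbb C$. A subsequence converges to an element of $\pi_1X$ conjugating one triple to the other, a contradiction.
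\end{proof}

\begin{thm}[Hodgson--Kerckhoff \cite{HK05, HK08}] \label{thm:HK}
Let $\mu$ be a slope on a one-cusped hyperbolic 3-manifold with $|\mu|/\sqrt{\mathrm{Area}}\geq7.6$, where $\mathrm{Area}$ is the area of the cusp torus. Then the filling along $\mu$ has a hyperbolic metric in which the core is a geodesic.
\end{thm}

\section{Construction of the manifolds} \label{sec:construction}

A \textit{block} is a finite volume hyperbolic 3-manifold whose boundary consists of totally geodesic thrice-punctured spheres, and whose cusps are annular. Each cusp joins two punctures of the boundary.

Any bijection between the punctures of two boundary pants is realized by an orientation-reversing isometry. Gluing blocks by such isometries gives a complete structure, because the cusp cross-sections of a fixed small circumference match up. The annular cusps join into \textit{strands}, and the closed strands are the torus cusps of the result.

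\subsection{The pretzel block}

The $(2,2,2)$-pretzel link is hyperbolic \cite{Men84}. It bounds a pair of pants made of two discs and three vertical bands, each band having one full twist. This surface is incompressible, hence isotopic to a totally geodesic one \cite{Ada85}. Cutting the link complement along it gives a block $\Theta$ with two boundary pants and three cusps. Cyclically permuting the bands gives a symmetry of $\Theta$ that preserves each oriented boundary component and permutes the cusps cyclically.

With a basepoint in front of the surface, $\pi_1\Theta$ is generated by meridians $u,v,w$ of the bands, with the single relation $uvw=1$. A path running down the front side of a band winds once around that band. Hence the boundary classes of the front pants are $uv^{-1},vw^{-1},wu^{-1}$.

The same description holds from behind, where the bands appear in the opposite order. Join the two basepoints through the gap between the first two bands. The meridians seen from behind are then $u$, $v$ and $(vu)^{-1}$. So the two boundary components give the pants triples $(a,b,c)$ and $(a,\bar b,\bar c)$, where
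$$a=uv^{-1},\qquad b=vuv,\qquad c=v^{-1}u^{-2},\qquad \bar b=vbv^{-1},\qquad \bar c=u^{-1}cu.$$

Let $P$ and $\bar P$ be the corresponding boundary planes of $\widetilde\Theta\subset\mathbb H^3$. We also refer to parabolic fixed points as \textit{cusps}. Each cusp of $\widetilde\Theta$ lies on exactly two boundary planes, a translate of $P$ and a translate of $\bar P$. Put
$$\bar B=vB=u^{-1}v^{-1}B,\qquad \bar C=u^{-1}C,\qquad D=u^{-1}A=v^{-1}A,$$
and note that $u^{-2}C=vC$. These identities give the following incidences:
\begin{equation} \label{eq:table}
\begin{array}{c|c}
\text{plane} & \text{fixed points of a pants triple}\\ \hline
P & A,\ B,\ C\\
\bar P & A,\ \bar B,\ \bar C\\
u^{-1}P=v^{-1}P & D,\ \bar C,\ v^{-1}B\\
u^{-1}\bar P=v^{-1}\bar P & D,\ vC,\ B
\end{array}
\end{equation}
The third row is the image under $u^{-1}$ of the fixed points of $(a,c,aba^{-1})$, and similarly for the fourth.

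\subsection{Gluing the blocks}

Let $\Delta$ be the double of a regular ideal octahedron along four faces, no two of which share an edge. This is the block used in \cite{CT08}. It has four boundary pants, which we label $1,2,3,4$. Any two of them, $i$ and $j$, are joined by exactly one cusp $ij$.

\begin{constr} \label{constr:X}
Let $\Theta_1\cup\Theta_2$ be the double of $\Theta$ along the boundary component covered by $\bar P$. It has two boundary pants, joined by three strands. Attach it to pants $1$ and $2$ of $\Delta$, and glue pants $3$ to pants $4$. Choose the bijections of punctures so that a single strand runs through the cusps of $\Delta$ in the cyclic order
$$21,\quad 23,\quad 41,\quad 24,\quad 34,\quad 31,$$
where $ij$ is traversed from $i$ to $j$. This strand passes through $\Theta_1\cup\Theta_2$ three times, always from pants $1$ to pants $2$.

To increase the Betti number, double $\Delta$ along three of its pants. The result has three strands joining its two boundary pants, and three closed strands. Each glued pants meets one of the first three strands. Changing a gluing by a transposition therefore absorbs a closed strand into one of them, without changing its ends. Absorb all three closed strands in this way. Insert $N$ copies of the resulting block in a row between pants $3$ and $4$, keeping the same overall matching of punctures. Call the result $X$.
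\end{constr}

The manifold $X$ has one cusp. All boundary curves of the gluing pants have the same slope $\lambda$, and we extend $\lambda$ to a basis $\lambda,\tau$. Since the strand crosses each boundary pants of $\Theta_1$ and $\Theta_2$ three times in the same direction, we can orient $\lambda$ so that
\begin{equation} \label{eq:coherent}
\text{in both $\Theta_1$ and $\Theta_2$, all of $a,b,c,\bar b,\bar c$ are conjugate to $\lambda$ in $\pi_1X$.}
\end{equation}
The graph dual to the decomposition into blocks has first Betti number $2N+2$. Hence every Dehn filling of $X$ has $b_1\geq 2N+1$.

By a \textit{triangle} we mean the set of fixed points of a pants triple.

\begin{lemma} \label{lem:chain}
Regard $\tau$ as an element fixing $A$. There is a finite sequence of triangles not containing $A$, in which consecutive triangles share a cusp, the first contains $B$, and the last contains $\tau B$.
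\end{lemma}

\begin{proof}
Call two cusps \textit{adjacent} if they lie in a triangle. Adjacent cusps lie in at least two triangles, so it suffices to join $B$ to $\tau B$ by a path of adjacent cusps avoiding $A$.

Each lift of a gluing pants is tiled by ideal triangles. In a lift through $A$, consecutive neighbors of $A$ in the tiling are adjacent. Two consecutive lifts through $A$ bound a lift of $\Delta$ or of $\Theta$, and it remains to get from a neighbor in one to a neighbor in the other. In $\Delta$, use the side opposite $A$ of one of the doubling faces. In $\Theta$, use the path $B,D,\bar C$ from (\ref{eq:table}), or its image under a symmetry.
\end{proof}

\textbf{Standing assumptions.} Fix a sequence as in Lemma \ref{lem:chain}, with $k$ triangles. Fix $m\geq19$, and let $M=X(q\lambda-m\tau)$ with $q$ coprime to $m$ and
\begin{equation} \label{eq:q}
q>3k(m+27).
\end{equation}
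Let $g\in G=\pi_1M$ be the class of the core, so that $\lambda$ maps to $g^m$ and $\tau$ maps to $g^q$. Take $q$ large enough for Lemma \ref{lem:filling}. Applying part (ii) to finitely many commutators, we arrange that the elements of each pants triple remain pairwise noncommuting in $G$, and that no element of our $k$ triples commutes with $a$ in $G$. By part (i), $\langle g\rangle$ is a maximal cyclic subgroup.

Until the end of the proof of Theorem \ref{thm:main}, we suppose that $\phi$ is a pseudo-Anosov flow without perfect fits on $M$.

\section{The filling core I: Existence of a fixed point} \label{sec:free}

In this section we prove the following.

\begin{prop} \label{prop:fixed}
The element $g$ fixes a point of $\OO$.
\end{prop}

Suppose not. We will show that all long overlaps between axes of conjugates of $g$ have nearly the same length. A pants relation bounds this length in terms of $m$, and Lemma \ref{lem:chain} then bounds $q$.

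\subsection{Coordinates on the ideal circle}

Let $x$ be a conjugate of $g$. The \textit{sides} of $x$ are the two components of $\partial\OO\setminus\{x^\pm\}$. A chord is \textit{crossing} for $x$ if it has one endpoint on each side. Choose a nonsingular stable leaf $\ell$ with crossing chord. On each side choose a homeomorphism $t$ to $\mathbb R$ that vanishes at the ideal point of $\ell$ and satisfies $t(x\xi)=t(\xi)+1$. We make all choices for $g$ and transport them by conjugation.

A \textit{span} of a side is a closed subinterval bounded by a chord. A span has length less than $1$, since a chord neither links its $x$-translate nor shares an endpoint with it.

\begin{lemma} \label{lem:spans}
The maximal spans of a side, ordered by their left endpoints, form a bi-infinite sequence. The element $x$ shifts this sequence by a positive integer, which we call the period of the side.
\end{lemma}

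\begin{proof}
By (F4), each point of the side is interior to a span, and each span lies in a maximal one. Maximal spans of the same foliation have disjoint interiors. If infinitely many maximal spans met a compact set, a subsequence would shrink to a point. Its terms would eventually lie in the interior of a fixed span, which is absurd.
\end{proof}

Name the sides $I$ and $I^*$, so that the period $p$ of $I$ is at least that of $I^*$. For a pair of points $\xi\in I$, $\xi^*\in I^*$, call $t(\xi)-t(\xi^*)$ its \textit{offset}. Let $\nu$ be the offset of some nonsingular unstable crossing chord, and put $n=|\nu|$. Any crossing chord lies between consecutive translates of the chosen chord of its foliation. Hence
\begin{equation} \label{eq:offset}
\begin{gathered}
\text{stable crossing chords have offset in }[-1,1],\\
\text{unstable crossing chords have offset in }[\nu-1,\nu+1].
\end{gathered}
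\end{equation}
For a conjugate $y$ of $g$ not commuting with $x$, put $L_x(y)=|t(y^+)-t(y^-)|$. This is defined by (F5).

\subsection{Lengths of overlaps}

\begin{lemma} \label{lem:dichotomy}
Either $L_x(y)\leq7$ or $|L_x(y)-n|\leq7$.
\end{lemma}

\begin{proof}
\textit{Step 1: an upper bound.} For $\zeta\in I$ put $E(\zeta)=\{t(\zeta)\}$. For $\zeta\in I^*$ let $E(\zeta)$ be the closed interval with endpoints $t(\zeta)$ and $t(\zeta)+\nu$. We claim that $E(y^-)$ and $E(y^+)$ are at distance at most $7$.

Otherwise write $\{y^\pm\}=\{\xi,\eta\}$, with $e=\max E(\xi)$, $e'=\min E(\eta)$ and $e'-e>7$. Let $J\subset I$ be the interval $e+1<t<e'-1$. It lies in one side $I'$ of $y$. A span of $I$ meeting $J$ misses $\xi$ and $\eta$, so it is a span of $I'$.

Conversely, let $\sigma$ be a span of $I'$ meeting $J$. If $\sigma$ contained both $x^\pm$, then $\xi$ and $\eta$ would lie in a single span of $I$ or $I^*$, which is impossible as $e'-e>7$. If it contained only $x^-$, its endpoint on $I$ would have $t>e+1$, and (\ref{eq:offset}) would give $\xi\in\sigma$. If it contained only $x^+$, we would likewise get $\eta\in\sigma$. So $\sigma$ is a span of $I$.

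Thus $I$ and $I'$ have the same maximal spans meeting $J$. Since $J$ has length greater than $5$, these include spans $\sigma_0,\dots,\sigma_{3p}$ that are consecutive in both sequences. The element $x$ shifts the first sequence by $p$. Since $y$ is conjugate to $x$, one of $y^{\pm1}$, say $y_1$, shifts the second in the same direction by at most $p$. Hence $xy_1$ and $y_1x$ agree on $\sigma_0$ and on $\sigma_p=x\sigma_0$. So $(y_1x)^{-1}xy_1$ preserves two different leaves of one foliation, and is trivial by (F1). This contradiction proves the claim.

\textit{Step 2: $y^-$ and $y^+$ lie on different sides.} Let $\delta$ be their offset, so $L_x(y)=|\delta|$. Assume $\nu\geq0$, the other case being symmetric. By Step 1, $-7\leq\delta\leq\nu+7$. It suffices to exclude $1<\delta<\nu-1$, in which case $\nu>2$.

Consider any linked pair of a stable and an unstable chord, both crossing for $x$. By (\ref{eq:offset}), the stable endpoint precedes the unstable endpoint on $I$. So the type, stable or unstable, of the first endpoint counterclockwise from $x^+$ is the same for all such pairs. The four endpoints alternate in type, so $x^-$ gives the same type as $x^+$. As $G$ preserves orientation, every conjugate of $x$ gives this type too.

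Let the fixed points of $y$ have coordinates $\theta$ on $I^*$ and $\theta+\delta$ on $I$. Choose an integer $i$ with $\theta<i<\theta+\delta$. Choose a translate of the chosen unstable chord, with coordinates $\theta'$ on $I^*$ and $\theta'+\nu$ on $I$, such that $\theta+\delta-\nu<\theta'<\theta$. This chord links the chord of $x^i\ell$. Of the four complementary arcs, two opposite ones contain $x^\pm$ and the other two contain $y^\pm$. So $x$ and $y$ give different types, a contradiction.

\textit{Step 3: $y^-$ and $y^+$ lie on the same side.} By Step 1, $L_x(y)\leq n+7$. We may assume $L_x(y)>7$ and $n>4$. It suffices to prove that
\begin{equation} \label{eq:symmetric}
L_x(y)>2\quad\Longrightarrow\quad L_y(x)\geq n-2,
\end{equation}
because applying this a second time, with $x$ and $y$ exchanged, gives $L_x(y)\geq n-2$.

Let $I'$ be the side of $y$ not containing $x^\pm$. It has length greater than $2$ in the coordinate of $x$. So it contains endpoints of two stable crossing chords for $x$, and between them an endpoint of an unstable one. The other endpoints of these three chords lie in the side of $x$ not containing $y^\pm$. This is an interval of length $L_y(x)$ in the other side of $y$. In particular all three chords are crossing for $y$.

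Now use the coordinates of $y$. Write $(u_1,u_2)$ for the endpoints of the unstable chord and $(s_1,s_2)$ for those of one of the stable chords, with index $1$ on $I'$. By (\ref{eq:offset}), the number $(u_1-s_1)-(u_2-s_2)$ has absolute value at least $n-2$, and its sign does not depend on the stable chord. Choose the stable chord for which $u_1-s_1$ has the opposite sign. Then $L_y(x)\geq|u_2-s_2|\geq n-2$, which is (\ref{eq:symmetric}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Let $\rho_x\subset T^s$ be the axis of $x$. Parametrize it so that $\ell$ is at $0$ and $x$ translates by $1$. Let $o_x(y)$ be the length of the projection of $\rho_y$ to $\rho_x$. This projection is $\rho_x\cap\rho_y$ if that is nonempty, and a point otherwise. The leaf $x^i\ell$ lies on $\rho_y$ exactly when $i$ is between $t(y^-)$ and $t(y^+)$. Hence $|o_x(y)-L_x(y)|\leq2$, and Lemma \ref{lem:dichotomy} gives
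$$o_x(y)\in[0,9]\cup[n-9,n+9].$$

By (F5), Lemma \ref{lem:tree} applies to the image in $G$ of any pants triple. Apply it to the triple $(a,b,c)$ of $\Theta_1$, whose elements are $m$th powers of conjugates of $g$. It gives two projection lengths whose sum or difference is $m\geq19$. If the sum is $m$, one of them lies in $(9,m]$, so $n\leq m+9$. If the difference is $m$, the larger lies in $[n-9,n+9]$ and the smaller does not. The smaller is then at most $9$, so $n\leq m+18$. In either case, every projection length is at most $m+27$.

Let $x$ be the conjugate of $g$ with $x^m=a$. By Lemma \ref{lem:tree}, the three axes of a pants triple have connected union. So the $3k$ axes of our sequence of triangles have connected union, and its projection to $\rho_x$ has length at most $3k(m+27)$. But this union contains $\rho_b$ and $x^q\rho_b$, so its projection has length at least $q$. This contradicts (\ref{eq:q}).
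\end{proof}

\section{The filling core II: Transverse pairs of pants} \label{sec:pants}

In this section $(a,b,c)$ is the image in $G$ of a pants triple whose three elements are conjugate to $\lambda$. By Proposition \ref{prop:fixed} and (F1), they have unique fixed points $A,B,C\in\OO$. These are distinct, and lie on distinct leaves. We use the same letters for their images in $T^s$ and $T^u$. The relation $abc=1$ gives
\begin{equation} \label{eq:relations}
aB=c^{-1}B,\qquad bC=a^{-1}C,\qquad cA=b^{-1}A.
\end{equation}

\subsection{Position of the fixed points}

\begin{lemma}
The element $g^m$ fixes every prong at its fixed point.
\end{lemma}

\begin{proof}
Otherwise none of $a,b,c$ preserves a direction at its fixed point in $T^s$. After a cyclic permutation, neither $A$ nor $B$ lies between the other two points. Then $a^{-1}C$ and $B$ lie in different directions at $A$, while $bC$ and $A$ lie in different directions at $B$. With $C'=a^{-1}C=bC$, this says $A\in(B,C')$ and $B\in(A,C')$, which is impossible.
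\end{proof}

Reversing the flow if necessary, we assume from now on that $g^m$ is positive.

In either tree, each direction at $A$ contains exactly one axis of $a$. It is the image of a prong, and we call it a \textit{ray} of $A$. A ray together with $A$ is a closed subtree, since $a$ has no second fixed point. Projecting to these rays gives the following, for $Y\neq A$ in $T^s$:
\begin{enumerate}[label=(R\arabic*)]
\item $(A,Y]\cap(A,a^{\pm1}Y]$ is contained in a ray of $A$;
\item $Y\notin[A,a^{-1}Y]$.
\end{enumerate}
The same holds for $b$ and $c$, and in $T^u$ for the triple $(c^{-1},b^{-1},a^{-1})$.

Write $Y\to Z$ if the unstable leaf of $Y$ meets the stable leaf of $Z$. For distinct $Y,Z\in\{A,B,C\}$, this means that $Z$ is on a ray of $Y$ in $T^s$, or equivalently that $Y$ is on a ray of $Z$ in $T^u$.

\begin{lemma} \label{lem:position}
There is no arrow between two of $A,B,C$. In both trees, none of these points lies between the other two.
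\end{lemma}

\begin{proof}
We first prove:
\begin{itemize}
\item[$(*)$] If one of the points is between the other two in one of the trees, then it lies on a ray of each of them, and there is no arrow between these two.
\end{itemize}
By symmetry we may assume $B\in(A,C)$ in $T^s$. The point $a^{-1}C=bC$ is in the same direction at $B$ as $C$. So $B\in[A,C]\cap[A,a^{-1}C]$, and $B$ is on a ray of $A$ by (R1). Using $cA=b^{-1}A$, we see likewise that $B$ is on a ray of $C$. If $C$ were on a ray of $A$, then $bC=a^{-1}C$ would lie in $(B,C)$. If $A$ were on a ray of $C$, then $A$ would lie in $[B,cA]=[B,b^{-1}A]$. Both contradict (R2) for $b$. This proves $(*)$.

Now suppose $B\in(A,C)$ in $T^s$. By $(*)$ we have $A\to B$ and $C\to B$, and there is no arrow between $A$ and $C$. So in $T^u$, both $A$ and $C$ lie on rays of $B$. If these rays were equal, $(*)$ would give an arrow between $A$ and $C$. Hence $B\in(A,C)$ in $T^u$ too, and $(*)$ gives $B\to A$. Back in $T^s$, we get $cA=b^{-1}A\in(B,A)\subset[C,A]$. This contradicts (R2) for $c$. By cyclic symmetry, none of the points is between the other two in $T^s$.

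Suppose $A\to B$. Then $B\in(A,aB)$ in $T^s$. Since $A$ and $C$ are in the same direction at $B$, we get $B\in[C,aB]=[C,c^{-1}B]$, contradicting (R2). The same argument for the triple $(b,a,bcb^{-1})$ excludes $B\to A$. By cyclic symmetry there are no arrows. The statement for $T^u$ now follows from $(*)$.
\end{proof}

\subsection{Shadows}

Let $H=\langle a,b,c\rangle$, and call the $H$-translates of $A,B,C$ \textit{vertices}. By Lemma \ref{lem:position}, $B$ and $C$ lie in a single quadrant $Q_A$ of $A$. Let $r_A$ be the unstable prong bounding it. Define $Q_Y$ and $r_Y$ for the other vertices $Y$ by symmetry and equivariance.

\begin{prop} \label{prop:shadow}
There is an $H$-invariant open disc $\Omega\subset\OO$, the shadow of the triple, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Omega/H$ is an open pair of pants with boundary classes $a,b,c$. Singular points in $\Omega$ have at most four stable prongs.
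\item $\Omega\cup\bigcup_Y r_Y$ is a union of rectangles. The unstable sides of each rectangle lie on $r_Y$ and $r_Z$ for two distinct vertices $Y,Z$.
\item For each vertex $Y$, $\Omega$ lies in $Q_Y$ and contains the interior of a rectangle with corner $Y$. Every leaf crossing a prong that bounds $Q_Y$ meets $\Omega$. Every other vertex $Z$ lies in $Q_Y$, and so do the two prongs bounding $Q_Z$.
\item Either a stable arc in $\Omega$ joins $r_B$ to $r_C$, or there are stable arcs in $\Omega$ joining $r_A$ to $r_B$ and $r_A$ to $r_C$, with the first one starting closer to $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho_a,\rho_b,\rho_c$ be the images of $r_A,r_B,r_C$ in $T^s$. By Lemma \ref{lem:position}, $\rho_a$ and $\rho_b$ each follow $[A,B]$ and leave it at an interior point, and similarly for the other pairs. This gives (T1). Also $\rho_a$ and $\rho_b$ lie in the direction of $\rho_c$ at $C$, which gives (T2).

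In case (i) of Lemma \ref{lem:tree}, some nonsingular stable leaf would cross $r_A$, $r_B$ and $r_C$. One of $A,B,C$ would then be between the other two in $T^u$. So case (ii) or (iii) holds, and we have an embedded tree $\widetilde\Gamma\subset T^s$ on which $H$ acts freely.

Each edge of $\widetilde\Gamma$ lies on two boundary lines, the images of prongs $r_Y$ and $r_Z$. The stable arcs from $r_Y$ to $r_Z$ over this edge fill a disc with four convex corners, hence a rectangle.

Consider a point of $\widetilde\Gamma$ of valence $j\in\{3,4\}$. The $j$ incident rectangles lie in different complementary regions of the corresponding leaf. Cyclically consecutive regions are adjacent, since some $r_Y$ passes from one to the next through a nonsingular point. So the leaf has exactly $j$ prongs, and the rectangles fit together around its singular point. The rectangles therefore form an embedded copy of the ribbon surface of $\widetilde\Gamma$, bounded by the prongs $r_Y$. Let $\Omega$ be its interior. This proves (a) and (b).

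As $H$ acts freely on $\widetilde\Gamma$, the stable leaf of $A$ misses $\Omega$. So does $r_A$. Since $\Omega$ is connected and accumulates on both $r_A$ and $r_B$, it lies in $Q_A$. It contains a one-sided neighborhood of a fundamental domain of $r_A$. The translates of this neighborhood under negative powers of $a$ cover the interior of a rectangle with corner $A$. The sides of the translates of that rectangle cover both prongs bounding $Q_A$. The same holds at each vertex $Z$. Hence $Z$ and the prongs bounding $Q_Z$ lie in the closure of $Q_Y$. For $Z\neq Y$ they cannot meet its boundary, as they would then cross it. This proves (c).

If $\rho_b$ meets $\rho_c$, the first alternative of (d) holds. Otherwise case (ii) of Lemma \ref{lem:tree} holds for $(b,c,a)$. Then $\rho_a$, which is oriented away from $A$, meets $\rho_b$ before $\rho_c$.
\end{proof}

Let $\gamma$ be the closed orbit corresponding to $A$. It is freely homotopic to $g^{\pm1}$.

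\begin{lemma} \label{lem:prongs}
The orbit $\gamma$ has at least $m/2$ stable prongs. In particular, $\Omega$ contains no lift of $\gamma$.
\end{lemma}

\begin{proof}
Let $d$ be the order of the rotation that $g$ induces on its stable prongs. It suffices to show $d\geq m/2$. Write $a=x^m$ with $x$ conjugate to $g$. Then $x^d$ preserves $Q_A$, and we parametrize $\rho_a$ so that $x^d$ translates by $d$. By Lemma \ref{lem:tree}, after a cyclic permutation, $\rho_a$ shares an edge $e$ of length at least $m/2$ with $\rho_b$ or $\rho_c$. Let $Z\in\{B,C\}$ be the corresponding vertex.

Suppose $d<m/2$. By (F3), some singular point $s\in Q_A$ is opposite to $A$ in a rectangle $R$. After applying a power of $x^d$, the stable leaf of $s$ lies in the interior of $e$. The arc of this leaf from $r_A$ to $r_Z$ contains no singular point, so it ends before reaching $s$. The unstable leaf of $Z$ therefore crosses $R$ and meets the stable leaf of $A$. This contradicts Lemma \ref{lem:position}.

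The last statement follows from Proposition \ref{prop:shadow}(a), since $m/2>4$.
\end{proof}

\subsection{Identifying the orbit with the core}

The quotient $(\Omega\times\mathbb R)/H$ is a bundle over $S=\Omega/H$ whose fibers are flow lines. A section gives an immersion $S\to M\setminus\gamma$ transverse to the flow.

We choose the section so that this immersion is proper. By Proposition \ref{prop:shadow}(c), the end of $S$ at $A$ is the quotient by $\langle a\rangle$ of the union of the translates of a thin rectangle with corner $A$. Near $\gamma$, the flow is the suspension of the standard pronged map. In this model, sweeping a short diagonal of the quadrant $m$ times along $\gamma$ gives a transverse annulus converging to $\gamma$. This annulus is a section over the end. Do the same at the other two ends and extend over the compact part of $S$.

\begin{prop} \label{prop:core}
Some homeomorphism of $M$ homotopic to the identity carries $\gamma$ to the filling core.
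\end{prop}

\begin{proof}
We first check that $M\setminus\gamma$ is hyperbolic. It is irreducible because $\gamma$ is essential, and it is not Seifert fibered because $M$ is hyperbolic. Let $\Sigma$ be an incompressible torus in it. In $M$, the torus $\Sigma$ lies in a ball or bounds a solid torus $V$. In the first case it lifts to the complement in $\OO\times\mathbb R$ of the lifts of $\gamma$. This is impossible, as that complement has free fundamental group.

In the second case $\gamma\subset V$, and $\pi_1V$ maps isomorphically onto the maximal cyclic group $\langle g\rangle$. Lift $V$ and $\gamma$ to $\widehat M=\widetilde M/\langle g\rangle$. A compressing disc for $\partial V$ outside $V$ would be bounded by a meridian. It would give a sphere meeting $\gamma$ algebraically once, although $H_2(\widehat M)=0$. So $\pi_1(V\setminus\gamma)$ injects into $\pi_1(\widehat M\setminus\gamma)\cong\mathbb Z^2$, and $\Sigma$ is peripheral. By Thurston's hyperbolization theorem, $M\setminus\gamma$ is hyperbolic.

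The ends of $S$ give a pants triple in $\pi_1(M\setminus\gamma)$ that maps to $(a,b,c)$. Each of its elements has intersection number $\pm m$ with the meridian $\mu$ of $\gamma$. By (\ref{eq:pants}), one of them has length at most $2$. Hence $2|\mu|\geq m\cdot\mathrm{Area}$, and
$$\frac{|\mu|}{\sqrt{\mathrm{Area}}}\geq\frac m2\Big(\frac{\sqrt3}2\Big)^{1/2}>8.$$
By Theorem \ref{thm:HK}, $\gamma$ is a geodesic for some hyperbolic metric on $M$. Since $\gamma$ is freely homotopic to the core up to orientation, Mostow rigidity finishes the proof.
\end{proof}

We may therefore assume $X=M\setminus\gamma$. The orbit space of $\widetilde X$ is the universal cover of $\OO$ minus the lifts of $\gamma$. Let $\widehat\OO$ be the corresponding branched cover of $\OO$. Its branch points are identified with the cusps of $\widetilde X$, and each has infinitely many prongs. By the stable or unstable leaf of a cusp we mean the union of all its prongs of that type. The complementary regions of such a leaf are its \textit{sectors}. A sector consists of two quadrants and the prong between them.

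Let $R\subset\widetilde X$ be a plane covering a boundary pants of $\Theta_1$ or $\Theta_2$. By (\ref{eq:coherent}), the results above apply to its pants triple $(a,b,c)$. By Lemma \ref{lem:filling}(iii), the triple given by the ends of $S$ is conjugate to this one in $\pi_1X$. So $\Omega$ has a lift $\Omega(R)\subset\widehat\OO$ that is invariant under $\langle a,b,c\rangle$ and whose vertices are the cusps of $R$. Proposition \ref{prop:shadow} holds for this lift. We call the quadrant at a cusp $Y$ that contains $\Omega(R)$ the \textit{quadrant of $R$ at $Y$}. It is also the quadrant containing the other cusps of $R$.

The straight-line homotopy is a proper homotopy from $S$ to the geodesic pants. We use it to transfer the coorientation of $S$ by the flow to the geodesic pants, and hence to $R$.

\begin{lemma} \label{lem:planes}
Let $R$ and $(a,b,c)$ be as above.
\begin{enumerate}[label=(\roman*)]
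\item If the stable leaf of a cusp $Z$ meets $\Omega(R)$, then $Z$ lies strictly on the positive side of $R$. If its unstable leaf meets $\Omega(R)$, then $Z$ lies strictly on the negative side.
\item Let $W$ be the stable or unstable leaf of a cusp. At $B$ and at $C$, take the prong of the other foliation that bounds the quadrant of $R$. Suppose that these two prongs lie in different sectors of $W$. Then $W$ meets $\Omega(R)$. If $W$ is stable, $A$ lies in the same sector as $B$. If $W$ is unstable, $A$ lies in the same sector as $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Proposition \ref{prop:shadow}(c), $Z$ is not a cusp of $R$. The lift $\widetilde S\subset\widetilde X$ of $S$ is a graph over $\Omega(R)$, so it is a properly embedded plane that each orbit crosses at most once. The lifted homotopy from $\widetilde S$ to $R$ misses a small horoball at $Z$. So $Z$ lies on corresponding sides of $\widetilde S$ and $R$. An orbit in the stable leaf of $Z$ converges to $Z$ in forward time. If it crosses $\widetilde S$, then $Z$ is on the positive side. The unstable case is the same in backward time.

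(ii) Suppose $W$ is stable. No stable arc joins $r_B$ to $r_C$, so the second alternative of Proposition \ref{prop:shadow}(d) holds. Starting from $A$, the prong $r_A$ meets the sector containing $B$ and later the sector containing $C$. It crosses $W$ at most once, so it crosses exactly once, and $A$ is in the sector containing $B$. By Proposition \ref{prop:shadow}(c), $W$ meets $\Omega(R)$.

If $W$ is unstable, apply this argument to the reversed flow and the triple $(a^{-1},c^{-1},b^{-1})$, which is positive for that flow. The quadrants of $R$ are unchanged, since they are determined by the cusps of $R$. We find that $A$ is in the sector containing $C$, and that $W$ crosses the stable prong bounding the quadrant of $R$ at $A$. Again $W$ meets $\Omega(R)$ by Proposition \ref{prop:shadow}(c).
\end{proof}

\section{Flows through the pretzel block} \label{sec:block}

Call a boundary pants of $\Theta_i$, or a plane covering it, an \textit{exit} if its coorientation points out of $\Theta_i$. The pants shared by $\Theta_1$ and $\Theta_2$ is an exit for one of them. Call that block $\Theta$, and use the notation of (\ref{eq:table}) for it. Thus $\bar P$ and its translates are exits of $\widetilde\Theta$.

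\begin{lemma} \label{lem:exits}
The plane $P$ is not an exit. Distinct exit planes of $\widetilde\Theta$ have disjoint shadows.
\end{lemma}

\begin{proof}
If both boundary pants were exits, their sum would have intersection number zero with every closed curve in $X$. But they are properly homotopic to positively transverse surfaces, and some closed orbit meets these surfaces.

If the shadows of two exit planes met, the stable leaf of some cusp would meet both, because such leaves are dense. By Lemma \ref{lem:planes}(i), this cusp would be strictly on the positive side of both planes. These sides are disjoint.
\end{proof}

\begin{lemma} \label{lem:different}
At some cusp of $\widetilde\Theta$, the two boundary planes through that cusp have different quadrants.
\end{lemma}

\begin{proof}
Suppose not. Take an arc $\ell$ of a nonsingular stable leaf that crosses one of the rectangles of $\Omega(P)$, from $r_{Y_1}$ to $r_{Y_2}$. Let $R_i$ be the exit plane through $Y_i$. Disjoint geodesic planes share at most one ideal point, so $R_1\neq R_2$. By assumption $\Omega(R_i)$ contains the end of the open arc $\ell$ near $r_{Y_i}$.

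These two shadows are disjoint, so $\ell$ leaves $\Omega(R_1)$ at an interior point. By Proposition \ref{prop:shadow}(b), it does so through an unstable prong of a cusp $Z$ of $R_1$. This prong meets $\Omega(P)$, so $Z$ is strictly on the negative side of $P$. As $Z$ is a cusp of $\widetilde\Theta$, this makes $P$ an exit, contradicting Lemma \ref{lem:exits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We already know that $M$ is hyperbolic and that $b_1(M)\geq N$. It remains to reach a contradiction from the existence of $\phi$.

By Lemma \ref{lem:different} and the symmetry of $\Theta$, we may assume that $P$ and $\bar P$ have different quadrants at $A$. These are separated by the stable leaf or by the unstable leaf of $A$. Fix a foliation for which this happens, and write $W(Y)$ for its leaf through a cusp $Y$. For a plane $R$ through $Y$, call the sector of $W(Y)$ containing the quadrant of $R$ the \textit{$R$-sector}.

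By (\ref{eq:table}), the leaf $W(A)$ separates $B$ from $\bar C$. So does $W(D)=u^{-1}W(A)$. It follows that $A$ and $D$ lie in a single sector of $W(B)$, namely the one containing $\bar C$. The two boundary planes through $B$ contain $A$ and $D$ respectively. Hence their quadrants at $B$ lie in one sector, and are bounded by the same prong of the other foliation. The same argument applies at $\bar C$. So at every translate $Y$ of $B$ or $C$ under $\pi_1\Theta$, both boundary planes determine the same prong of the other foliation. We denote it by $e_Y$.

The disjoint leaves $W(A)$ and $W(D)$ occur between $B$ and $\bar C$ in one of two orders.

\textit{Case 1: the order is $B$, $W(A)$, $W(D)$, $\bar C$.} By Proposition \ref{prop:shadow}(c), $e_C$ lies in the $P$-sector of $W(A)$. Likewise $e_{v^{-1}B}$ lies in the sector of $W(D)$ containing $\bar C$, and hence in the $\bar P$-sector of $W(A)$.

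Apply $u^{-1}$. Since $u^{-1}v^{-1}B=\bar B$, we find that $e_{\bar C}$ and $e_{\bar B}$ lie in different sectors of $W(D)$, and that $e_{\bar B}$ lies in the $u^{-1}\bar P$-sector. This sector contains $B$, and therefore $A$. So $A$ is in the same sector of $W(D)$ as $\bar B$.

By Lemma \ref{lem:planes}(ii) for the triple $(a,\bar b,\bar c)$, the leaf $W(D)$ is stable and meets $\Omega(\bar P)$. By Lemma \ref{lem:planes}(i), $D$ is strictly on the positive side of $\bar P$. This is impossible, because $D$ is a cusp of $\widetilde\Theta$ and $\bar P$ is an exit.

\textit{Case 2: the order is $B$, $W(D)$, $W(A)$, $\bar C$.} Now $e_{vB}$ lies in the $\bar P$-sector of $W(A)$. The prong $e_{vC}$ lies in the sector of $W(D)$ containing $B$, and hence in the $P$-sector of $W(A)$.

Apply $v^{-1}$. We find that $e_B$ and $e_C$ lie in different sectors of $W(D)$, and that $e_C$ lies in the $v^{-1}P$-sector. This sector contains $\bar C$, and therefore $A$. So $A$ is in the same sector of $W(D)$ as $C$.

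By Lemma \ref{lem:planes}(ii) for the triple $(a,b,c)$, the leaf $W(D)$ is unstable and meets $\Omega(P)$. So $D$ is strictly on the negative side of $P$, and $P$ is an exit. This contradicts Lemma \ref{lem:exits}.

Both cases are impossible, so $\phi$ does not exist.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cusped}]
We use the following theorem of Schleimer--Segerman and Agol--Tsang \cite[Theorem 5.1]{AT24}. Fill each cusp of a veering triangulation along a slope meeting the ladderpole class at least twice. The result carries a pseudo-Anosov flow in which the cores are orbits, with these intersection numbers as their numbers of prongs, and every perfect fit rectangle meets a lift of a core. If all the intersection numbers are at least three, the cores are singular, so the flow has no perfect fits.

Suppose that $X\setminus L$ has a triangulation as in the statement. For large $q$, the slope $q\lambda-19\tau$ meets the ladderpole class on the cusp of $X$ at least three times. Filling along this slope and the meridians of $L$ contradicts Theorem \ref{thm:main}.
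\end{proof}

\section{Discussion and further questions} \label{sec:questions}

Each manifold in Theorem \ref{thm:main} has a fibered finite cover \cite{Ago13}, and this cover carries a flow without perfect fits. Our obstruction depends on the conjugacies (\ref{eq:coherent}), which covers can destroy. It would be interesting to know whether the least degree of a cover carrying such a flow can be arbitrarily large.

The bound $m\geq19$ comes from the constants in Section \ref{sec:free}, which we have not tried to optimize. We do not know whether all but finitely many fillings of $X$ fail to carry a flow without perfect fits.

Finally, the exterior of a knot in $S^3$ cannot contain a pair of pants with three coherently oriented essential boundary curves. Does every hyperbolic knot complement in $S^3$ carry a pseudo-Anosov flow without perfect fits, if singular orbits are allowed in its interior?

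\end{document}
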